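\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\ot}{\otimes}
\newcommand{\tr}[1]{\mathrm{tr}[#1]}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\ip}[1]{\langle#1\rangle}

\title{\Large\textbf{Converting unknown quantum operations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a set of input-output pairs of quantum states or quantum channels, we ask at which rate uses of an unknown input can be converted, with vanishing error, into uses of the corresponding output. We show that the optimal rate is determined by a single-copy condition on the Gram operators of Stinespring dilations. No symmetry, smoothness or constant rank is required. The only hypothesis is that the operator systems of the outputs have locally constant dimension, which is automatic for states and for unitary gates. Two rounds of parallel calls turn out to be as good as any adaptive protocol. For smooth families of noisy channels the condition becomes a closed formula in terms of Fisher informations. For unitary gates it asks for a positive map, so that an unknown gate in dimension $d$ can be transposed at rate $1$ and inverted at rate $1/(d-1)$. Where a family of states changes rank, Fisher information no longer suffices and the completely positive extension problem reappears.
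\end{abstract}

\section{Introduction}

This paper is concerned with the rate at which one unknown quantum operation can be converted into another.

Heinosaari, Jivulescu, Reeb and Wolf \cite{HJRW} asked when a single device can perform all transformations $\rho_i\mapsto\rho'_i$ on a given list. The question is a semidefinite program. It has a transparent answer for pure inputs, where one compares Gram matrices \cite{CJW}, and for two qubit states, where one compares a one-parameter family of trace norms \cite{AU}. The second criterion already fails for qutrits \cite{HJRW}.

We pose the question for many copies, and admit channels as well as states. Let $K$ be a set of pairs $(T,T')$ of finite-dimensional channels. A device may call $T$ a total of $n$ times, knowing only that $(T,T')\in K$, and has to achieve
\begin{equation}
n\text{ calls to }T~\longmapsto~T'^{\,\ot\lfloor rn\rfloor}
\end{equation}
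with an error that vanishes uniformly on $K$. The supremum of the possible rates $r$ is denoted by $R(K)$. For finite $K$ the device can simply identify $T$, so the interest lies in infinite families. Cloning, amplifying the purity of a state, programming a channel by copies of a state, and inverting a gate are all of this form. We address two questions:
\begin{itemize}
\item[{\it(Q1)}] Can $R(K)$ be read off from single copies of the inputs and outputs?
\item[{\it(Q2)}] When does the answer reduce to a closed criterion, like that of Alberti and Uhlmann?
\end{itemize}
Our main result (Theorem \ref{th:main}) answers {\it(Q1)}. Roughly, the rates up to $R(K)$ are those for which any nearby dilations $V_x$ of inputs can be matched by dilations $V'_x$ of the outputs, in the sense that
\[
r\,\tr{\tau(\1-V_x'^\dagger V'_y)}~=~\tr{\omega(\1-V_x^\dagger V_y)}\qquad\text{to leading order}.
\]
Here $\tau$ is a state sent into $T'$ by the user, and $\omega$ is a state which the device sends into $T$ in response. The inputs are arbitrary channels. The outputs are subject to one hypothesis (subsection \ref{sec:opsys}), which is void when they are states. We then evaluate the condition in three situations and so give answers to {\it(Q2)}.

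The closest earlier work is that of Yamaguchi and Tajima \cite{YT}. Using local asymptotic normality \cite{KG}, they determined $R(K)$ when $K$ is the orbit of one pair of states under a compact Lie group. Their formula involves a one-parameter family of Fisher information matrices. It was preceded by results for pure inputs \cite{Mar,YMST}, and the qubit case was found independently in \cite{KM}. For channels, the local geometry of dilations has been used to study estimation \cite{FI,ZJ} and monotone metrics \cite{Mat}, and there are bounds for cloning \cite{SGKS} and for transforming a single gate \cite{OYM}. We know of no earlier general rate formula for channels, or for families of states whose rank varies.

Several ideas in the proof are borrowed. Localizing by a preliminary estimate goes back to Le Cam. Random purification \cite{TWZ} has been applied to cloning in \cite{FGSS}; we use its version for channels \cite{GMZ,YNM}. Following Gram operators through a circuit is the adversary method, cf.~\cite{LMR}. The principal new step is to reduce arbitrary dilations of the tensor powers $T_x'^{\ot m}$ to dilations of single copies (Proposition \ref{prop:single}).

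\medskip

Section \ref{sec:basic} collects the notions we need, and Section \ref{sec:main} states the main theorem. Its two directions are proved in Sections \ref{sec:ach} and \ref{sec:conv}. In Section \ref{sec:closed} we derive closed criteria for unitary gates, for noisy channels, and for states of varying rank. Two auxiliary lemmas are proved in the appendices.

\section{Basic notions and first observations}\label{sec:basic}

All spaces are finite-dimensional, $\cM_a$ denotes the $a\times a$ matrices, and $\|\cdot\|$ is the operator norm.

\subsection{Protocols and rates}

Throughout, $K$ is a nonempty closed set of pairs of channels $T:\cM_a\to\cM_b$ and $T':\cM_{a'}\to\cM_{b'}$. States correspond to $a=1$ or $a'=1$. A \emph{protocol} $\Theta$ with $n$ calls is a circuit of fixed channels, with quantum memory, into which $T$ is inserted $n$ times. With the diamond norm $\|\cdot\|_\diamond$ we put
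\[
\Delta_n(r)~:=~\inf_\Theta\,\sup_{(T,T')\in K}\big\|\Theta[T]-T'^{\,\ot\lfloor rn\rfloor}\big\|_\diamond~.
\]
A rate $r>0$ is \emph{achievable} if $\Delta_n(r)\to0$. The supremum of the achievable rates is $R(K)$, with $\sup\emptyset:=0$.

\subsection{Dilations and Gram operators}

A \emph{dilation} of $T$ is an isometry $V:\C^a\to\C^b\ot\cE$ with $T(X)=\mathrm{tr}_{\cE}[VXV^\dagger]$. For inputs we always take $\cE=\C^{ab}$. For outputs the environment is arbitrary and may be enlarged when convenient. Two dilations of one channel then differ by an isometry between the environments. We omit tensor factors $\1$.

The appropriate distance between isometries is $D(V,W):=\|\1-V^\dagger W\|^{1/2}$. A ball of radius $\delta$ has width $\delta$ in some directions and width $\delta^2$ in others. These correspond to the standard and the Heisenberg limit of estimation.

\begin{lemma}[Distance of isometries]\label{lem:dist}
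$D$ is a metric, $\|V-W\|\leq\sqrt2\,D(V,W)$, and $D(V^{\ot n},W^{\ot n})\leq\sqrt n\,D(V,W)$. In fixed dimensions, a set of diameter at most $\delta$ contains a $\zeta\delta$-net whose size is bounded in terms of $\zeta$ alone.
\end{lemma}
\begin{proof}
For isometries $V,W,V_0$ one has
\begin{align}
\1-V^\dagger W&=(\1-V^\dagger V_0)+(\1-V_0^\dagger W)-(V-V_0)^\dagger(W-V_0)\label{eq:id1}\\
&=(V-V_0)^\dagger(V-W)+V_0^\dagger(V-W)~.\label{eq:id2}
\end{align}
Setting $W=V$ in \eqref{eq:id1} gives the norm bound, and then \eqref{eq:id1} gives the triangle inequality. The bound on tensor powers follows by telescoping. Finally, fix $V_0$ in the set. The points $\big((V-V_0)/\delta,\,V_0^\dagger(V-V_0)/\delta^2\big)$ lie in a fixed bounded region, and by \eqref{eq:id2} a sufficiently fine net for them is a $\zeta\delta$-net for $D$.
\end{proof}

To dilations $V_0,\ldots,V_l$ with a common environment we associate the operators $\Gamma_{xy}:=\1-V_x^\dagger V_y$, and likewise $\Gamma'_{xy}$ to dilations $V'_x$. For any array $\varphi$ we write $\widehat\varphi_{xy}:=\varphi_{x0}+\varphi_{0y}-\varphi_{xy}$. Thus $\widehat\Gamma_{xy}=(V_x-V_0)^\dagger(V_y-V_0)$ by \eqref{eq:id1}.

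\begin{lemma}[Padding the environment]\label{lem:pad}
Let $\delta\to0$ and $\Gamma'_{xy}=O(\delta^2)$. Let $\varphi=O(\delta^2)$ be a Hermitian scalar matrix with zero diagonal, such that the eigenvalues of $\widehat\varphi$ are at least $-o(\delta^2)$. Then the same channels have dilations for which $\Gamma'_{xy}$ is replaced by $\Gamma'_{xy}+\varphi_{xy}\1+o(\delta^2)$.
\end{lemma}
\begin{proof}
Adding a suitable number $o(\delta^2)$ to all off-diagonal entries of $\varphi$ makes $\widehat\varphi\geq0$. By the Schur product theorem, the matrix with entries $e^{-\varphi_{xy}}=e^{-\varphi_{x0}}e^{\widehat\varphi_{xy}}e^{-\varphi_{0y}}$ is then positive. It is therefore the Gram matrix of unit vectors $\xi_x$, and we take $V'_x\ot\xi_x$.
\end{proof}

\subsection{The operator system of a channel}\label{sec:opsys}

The operator system of $T'$ is $\cS(T'):=\{V'^\dagger hV'\}$, where $h$ runs over the operators on the environment of any dilation $V'$ \cite{DSW}. We call two input states \emph{equivalent} for $T'$, and write $\tau\sim\tau_0$, if they agree on $\cS(T')$. This means that they produce the same state of the environment. Our standing hypothesis is:
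\begin{equation}\label{eq:H}
\dim\cS(T')~\text{ is locally constant on }K.
\end{equation}
It holds if the outputs are states or isometries, where $\cS(T')=\C\1$. It also holds if they have invertible Choi matrices, where $\cS(T')=\cM_{a'}$.

\begin{lemma}[Bounded preimages]\label{lem:pre}
There is a constant $c_K$ such that, for every dilation $V'$ of an output $T'$, each $S\in\cS(T')$ equals $V'^\dagger hV'$ for some $h$ with $\|h\|\leq c_K\|S\|$. If $S$ is Hermitian or anti-Hermitian, $h$ can be chosen likewise.
\end{lemma}
\begin{proof}
The dilations with environment $\C^{a'b'}$ form a compact set on which $h\mapsto V'^\dagger hV'$ has locally constant rank. The nonzero singular values of this map are thus bounded below. Other environments are reached by a partial isometry. For the last claim take the Hermitian or anti-Hermitian part of $h$.
\end{proof}

\subsection{Results taken from the literature}

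\begin{itemize}
\item[{\it(F1)}] \emph{Random dilation} \cite{GMZ,YNM}. There are an encoding and a decoding channel, depending only on $a,b,n$, which turn $n$ parallel calls to any channel $T$ into $n$ parallel calls to $UV$. Here $V$ is a dilation of $T$, and $U$ is a Haar random unitary on $\C^{ab}$, the same in all calls.
\item[{\it(F2)}] \emph{Continuity of dilations} \cite{KSW}. If $V_1$ dilates $T_1$, then, after enlarging the environment, $T_2$ has a dilation $V_2$ with $\|V_1-V_2\|^2\leq\|T_1-T_2\|_\diamond$.
\item[{\it(F3)}] \emph{De Finetti theorem} \cite{CKMR}. The marginal on $q$ sites of a permutation-invariant state on $(\C^d)^{\ot p}$ is within $4d^2q/p$, in trace norm, of a mixture of states $\tau^{\ot q}$.
\end{itemize}

\section{A single-copy criterion}\label{sec:main}

A \emph{$\delta$-cluster} consists of pairs $(T_x,T'_x)\in K$, $x=0,\ldots,l$, and dilations $V_x$ of the $T_x$ with $\|\Gamma_{xy}\|\leq\delta^2$ for all $x,y$. A pair may occur several times, with different dilations.

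\begin{definition}[Gram condition]\label{def:G}
$K$ satisfies the \emph{Gram condition at rate $r$} if for all $l\geq1$ and $\epsilon>0$ there are $M,\delta_0>0$ with the following property. For every $\delta$-cluster of $l+1$ pairs with $0<\delta<\delta_0$, and every state $\tau_0\in\cM_{a'}$, there are dilations $V'_x$ of the $T'_x$ such that
\begin{itemize}
\item[(i)] $\|\Gamma'_{xy}\|\leq M\delta^2$ for all $x,y$;
\item[(ii)] for every state $\tau$ equivalent to $\tau_0$ for $T'_0$, there is a state $\omega\in\cM_a$ with
\[
\big|\,r\,\tr{\tau\Gamma'_{xy}}-\tr{\omega\Gamma_{xy}}\,\big|~\leq~\epsilon\delta^2\qquad\text{for all }x,y.
\]
\end{itemize}
\end{definition}

\begin{theorem}[Optimal conversion rate]\label{th:main}
Let $K$ be a closed set of pairs of channels that satisfies \eqref{eq:H}.
\begin{itemize}
\item[(a)] If the Gram condition holds at rate $r$, then every rate below $r$ is achievable, and two rounds of parallel calls suffice.
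\item[(b)] If $r$ is achievable, then the Gram condition holds at rate $r$.
\end{itemize}
Hence $R(K)$ is the supremum of the rates at which the Gram condition holds.
\end{theorem}

\begin{remark}
Fix dilations $W_x$ of the $T'_x$. The possible arrays $\Gamma'$ are exactly $\1-W_x^\dagger Z_{xy}W_y$, where $(Z_{xy})$ is a positive block matrix of environment operators with $Z_{xx}=\1$. Suppose that $\cS(T'_0)=\cM_{a'}$, as is the case for states. Then $\tau=\tau_0$, and (i)--(ii) form a semidefinite program in $Z$ and $\omega$, in which the number of copies does not appear.
\end{remark}

\begin{remark}
The theorem does not cover outputs whose operator systems jump, such as a family of dephasing channels that includes the identity. It also concerns parallel use of the outputs; only the calls to the input may be adaptive.
\end{remark}

\section{Achievability}\label{sec:ach}

The protocol obtains access to a dilation of $T$, locates it, and then converts it locally. The second step is the following lemma, proved in Appendix \ref{app:est}.

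\begin{lemma}[Locating an isometry]\label{lem:est}
For $\eta>0$ there is $c_0$ such that the following holds for large $n$. From at most $\eta n$ parallel calls to an unknown isometry $V:\C^a\to\C^b\ot\C^{ab}$, a measurement with finitely many outcomes yields an isometry $\widehat V$ for which $\min_\theta D(\widehat V,e^{\I\theta}V)\leq c_0/\sqrt n$ with probability at least $1-\eta$.
\end{lemma}

\begin{proposition}[Local conversion]\label{prop:local}
Assume the Gram condition at rate $r$, and let $0<r_1<r$ and $c_1,\eta>0$. For all large $n$ and every isometry $V_*$ there is a protocol with the following property. If $(T,T')\in K$ and $V$ is a dilation of $T$ with $D(V,V_*)\leq c_1/\sqrt n$, then it turns $n$ parallel calls to $V$ into $T'^{\ot m}$, $m=\lfloor r_1n\rfloor$, with error at most $\eta$.
\end{proposition}
\begin{proof}
Put $\delta:=2c_1/\sqrt n$. None of the constants below depends on $n$ or $V_*$.

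\emph{Step 1: a finite net.} Choose a $\zeta\delta$-net $V_0,\ldots,V_l$ among the dilations in question, with $l$ depending only on $\zeta$. By Definition \ref{def:G}(i) for two pairs, inputs with dilations at distance $\zeta\delta$ have outputs with dilations at distance $O(\zeta\delta)$. By Lemma \ref{lem:dist}, passing to the nearest net point thus changes both the $n$ calls and the target by $O(\zeta)$. Fixing $\zeta$ small, it suffices to achieve error $\eta/2$ on the net, which is a $\delta$-cluster.

\emph{Step 2: estimating the user's state.} Let $\epsilon>0$, and take $M$ from Definition \ref{def:G}. Let $\gamma>0$ be small. For a state $\sigma$, let $V^\sigma_x$ and $\Gamma^\sigma_{xy}$ be the dilations and operators provided for $\tau_0=(1-\gamma)\sigma+\gamma\1/a'$. Let $W_x$ be one fixed such family. Let $\mathcal C$ be the convex set of matrices $(\tr{\omega\Gamma_{xy}})_{xy}$ for states $\omega$, with distances measured entrywise.

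Let $\Pi$ be the Hilbert-Schmidt projection onto $\cS(T'_0)$. If a state $\tau$ satisfies $\|\Pi(\tau-\sigma)\|\leq\gamma/a'$, then
\[
(1-\gamma)\big(\tau-\Pi(\tau-\sigma)\big)+\gamma\1/a'
\]
is a state equivalent to $\tau_0$ and within $3\gamma$ of $\tau$ in trace norm. So $r\,\tr{\tau\Gamma^\sigma}$ lies within $(\epsilon+3\gamma rM)\delta^2$ of $\mathcal C$.

By Lemma \ref{lem:pre}, the coordinates of $\Pi\tau$ are expectations of uniformly bounded observables on the environment of $W_0$. By Chebyshev's inequality there are thus a number $q$ and a POVM $\{F_\sigma\}$ on $q$ environments, indexed by a fixed finite set of states, whose outcome on input $\tau^{\ot q}$ satisfies $\|\Pi(\tau-\sigma)\|\leq\gamma/a'$ except with probability $\gamma$. Put
\[
A'_{xy}~:=~\sum_\sigma\big(W_0^{\dagger\ot q}F_\sigma W_0^{\ot q}\big)\ot\Gamma^\sigma_{xy}~,\qquad\|A'_{xy}\|\leq M\delta^2.
\]
For small $\gamma$, the matrix $\alpha(\tau):=r\,\tr{\tau^{\ot(q+1)}A'}$ lies within $2\epsilon\delta^2$ of $\mathcal C$ for every $\tau$. Choose states $\omega_\tau$ that witness this.

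The function $\alpha$ has Lipschitz constant at most $r(q+1)M\delta^2$. Take a sufficiently accurate tomographic POVM $\{E_\sigma\}$ on $q'>q$ input sites, and put $A_{xy}:=\sum_\sigma E_\sigma\,\tr{\omega_\sigma\Gamma_{xy}}$. Then $|\tr{\tau^{\ot q'}(rA'_{xy}-A_{xy})}|\leq3\epsilon\delta^2$ for all $\tau$. Let $\mathrm{sym}$ denote the average over all permutations of $p\geq q'$ sites. Applying {\it(F3)} to Hermitian and anti-Hermitian parts, we get for large $p$
\begin{equation}\label{eq:mf}
\|\mathrm{sym}(rA'_{xy}-A_{xy})\|~\leq~7\epsilon\delta^2.
\end{equation}

\emph{Step 3: one block.} Define a dilation $\Xi_x$ of $T_x'^{\ot p}$ as follows. Select $q$ sites in random order, apply $W_x$ to them, and measure $\{F_\sigma\}$ on their environments. Apply $V^\sigma_x$ to the remaining sites. The selection and the outcome are kept coherently in the environment. Then
\[
\Xi_x^\dagger\Xi_y~=~\mathrm{sym}\sum_\sigma\big(W_x^{\dagger\ot q}F_\sigma W_y^{\ot q}\big)\ot(\1-\Gamma^\sigma_{xy})^{\ot(p-q)}.
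\]
The first factors sum to $(W_x^\dagger W_y)^{\ot q}$, and $W_x=W_0+O(\delta)$. Hence $\1-\Xi_x^\dagger\Xi_y$ is within $2qM\delta^2+o(\delta^2)$ of $p\,\mathrm{sym}A'_{xy}$.

Let $p':=\lceil p/r\rceil$, and let $J$ dilate the channel $X\mapsto\sum_\sigma\tr{X\,\mathrm{sym}E_\sigma}\,\omega_\sigma^{\ot p'}$. The isometries $\Phi_x:=V_x^{\ot p'}J$ satisfy
\[
\Phi_x^\dagger\Phi_y~=~\sum_\sigma\mathrm{sym}E_\sigma\,\big(1-\tr{\omega_\sigma\Gamma_{xy}}\big)^{p'}~=~\1-p'\,\mathrm{sym}A_{xy}+o(\delta^2).
\]
With \eqref{eq:mf} this gives $\|\Phi_x^\dagger\Phi_y-\Xi_x^\dagger\Xi_y\|\leq8\epsilon p'\delta^2$, once $p$ and then $n$ are large.

\emph{Step 4: decoding.} Take $k:=\lceil m/p\rceil$ blocks. They use $kp'\leq n$ calls when $p$ and $n$ are large. Form the block rows $\Phi:=(\Phi_0^{\ot k},\ldots,\Phi_l^{\ot k})$ and $\Xi:=(\Xi_0^{\ot k},\ldots,\Xi_l^{\ot k})$. By telescoping,
\[
\|\Phi^\dagger\Phi-\Xi^\dagger\Xi\|~\leq~8(l+1)\epsilon n\delta^2~=~32(l+1)c_1^2\epsilon~=:~\epsilon'.
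\]
Therefore $\big\||\Phi|-|\Xi|\big\|\leq\sqrt{\epsilon'}$. After enlarging the environment, the polar decompositions give an isometry $U$ with $\|U\Phi-\Xi\|\leq\sqrt{\epsilon'}$. The protocol applies $J^{\ot k}$, the calls, and $U$, and discards the environment. Surplus sites receive a fixed input and are discarded too. The error on the net is at most $2\sqrt{\epsilon'}$, which is below $\eta/2$ for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(a)]
In the first round, {\it(F1)} and Lemma \ref{lem:est} yield an isometry $V_*$ which, except with probability $\eta$, is within $c_0/\sqrt n$ of a dilation of $T$. Take the protocol of Proposition \ref{prop:local} for this $V_*$ and $c_1=3c_0$.

In the second round, use {\it(F1)} once, jointly for the calls of that protocol and for a further run of Lemma \ref{lem:est}. All these calls see the same dilation $V$. Conditionally on $V$, the estimation is independent of the other calls. Except with probability $\eta$, and up to an irrelevant phase of $V$, the estimate obeys $D(\widehat V,V)\leq c_0/\sqrt n$.

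When both estimates are good, there is a unitary $U$ on $\C^{ab}$ with $D(\widehat V,UV_*)\leq2c_0/\sqrt n$. The device picks one and applies $U^\dagger$ to every environment. The calls have now acted as $U^\dagger V$, which is a dilation of $T$ within $3c_0/\sqrt n$ of $V_*$, and the device decodes. The total error is at most $5\eta$, with at most $(1+2\eta)n$ calls. Since $\eta>0$ and $r_1<r$ were arbitrary, the claim follows.
\end{proof}

\section{Optimality}\label{sec:conv}

Let $r$ be achievable. In this section we consider a sequence of $\delta$-clusters of fixed size with $\delta\to0$. We suppress the sequence index and pass to subsequences freely. Equivalence of states refers to $T'_0$.

\begin{proposition}[Reduction to a single copy]\label{prop:single}
Let $\rho\in\cM_{a'}$ be a sequence of states with $\rho^{-1}=O(1)$. Along a subsequence there are dilations $V'_x$ with $\Gamma'_{xy}=O(\delta^2)$, and a matrix $\varphi$ as in Lemma \ref{lem:pad}, such that for every state $\tau\sim\rho$ some state $\omega$ satisfies
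\begin{equation}\label{eq:single}
r\big(\tr{\tau\Gamma'_{xy}}+\varphi_{xy}\big)~=~\tr{\omega\Gamma_{xy}}+o(\delta^2),
\end{equation}
uniformly in $\tau$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}(b)]
Suppose the Gram condition fails for some $l$ and $\epsilon<1$. Then there are clusters and states $\tau_0$ which violate it with $M\to\infty$ and $\delta\to0$. Put $\gamma:=\epsilon/3$ and apply the proposition to $\rho=(1-\gamma)\tau_0+\gamma\1/a'$. The matrix
\[
\big(\varphi_{xy}+\gamma\,\tr{\Gamma'_{xy}}/a'\big)/(1-\gamma)
\]
also meets the assumptions of Lemma \ref{lem:pad}. Padding by it gives operators $\Gamma''_{xy}=O(\delta^2)$. If $\tau\sim\tau_0$, then \eqref{eq:single} for $(1-\gamma)\tau+\gamma\1/a'$ reads
\[
(1-\gamma)\,r\,\tr{\tau\Gamma''_{xy}}~=~\tr{\omega\Gamma_{xy}}+o(\delta^2).
\]
Since $\|\Gamma_{xy}\|\leq\delta^2$ and $\gamma/(1-\gamma)<\epsilon$, both (i) and (ii) eventually hold, a contradiction.
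\end{proof}

The rest of the section proves Proposition \ref{prop:single}.

\subsection{Gram operators of a protocol}

Take a protocol with $n$ calls and error at most $\Delta:=\Delta_n(r)+1/n$, and put $m:=\lfloor rn\rfloor$. Dilate all its gates and replace the calls by $V_x$. Let $Z_{x,t}$ be the isometry accumulated before the $t$-th call, and $Z_{x,n+1}$ the whole circuit. Then
\[
\1-Z_{x,t+1}^\dagger Z_{y,t+1}~=~\sum_{u\leq t}Z_{x,u}^\dagger\Gamma_{xy}Z_{y,u}~.
\]
In particular $D(Z_{x,t},Z_{0,t})\leq\sqrt n\,\delta$. By {\it(F2)}, $Z_{x,n+1}$ lies within $\sqrt\Delta$ of a dilation $\Xi_x$ of $T_x'^{\ot m}$. With the unital completely positive map $\Lambda(X):=\frac1n\sum_{t\leq n}Z_{0,t}^\dagger XZ_{0,t}$ we obtain
\begin{equation}\label{eq:hybrid}
\1-\Xi_x^\dagger\Xi_y~=~n\Lambda(\Gamma_{xy})+O\big((n\delta^2)^{3/2}+\sqrt\Delta\,\big).
\end{equation}
We will use this for three different choices of $n$.

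\subsection{Reference dilations}

We claim that the $T'_x$ have dilations $W_x$ on $\cE:=\C^{a'b'}$ with
\begin{equation}\label{eq:ref}
D(W_x,W_0)=O(\delta).
\end{equation}
For $n=\lfloor1/(4\delta^2)\rfloor$ we eventually have $\|\1-\Xi_0^\dagger\Xi_x\|\leq n\delta^2+2\sqrt\Delta\leq1/2$. The fidelity $F$ of the Choi states of $T'_0$ and $T'_x$ thus obeys $F^m\geq1/2$, so that $1-F=O(\delta^2)$. Uhlmann's theorem gives dilations with $W_x=W_0+O(\delta)$. Then
\[
W_0^\dagger W_x=\1+\I H+O(\delta^2),\qquad H=H^\dagger=O(\delta).
\]
By Lemma \ref{lem:pre}, the projection of $H$ onto $\cS(T'_0)$ is $W_0^\dagger hW_0$ with $h=h^\dagger=O(\delta)$. Replacing $W_x$ by $e^{-\I h}W_x$, we may assume that $H$ is orthogonal to $\cS(T'_0)$.

Suppose that $\|H\|/\delta^2\to\infty$ along a subsequence. As $H$ is traceless, it is a positive multiple of $\tau_+-\tau_-$ for two orthogonal states, and $\tau_+\sim\tau_-$. Choose $n\to\infty$ such that $m\,\tr{(\tau_+-\tau_-)H}\to\pi$. Then $m\delta^2\to0$, and purifications $\psi_\pm$ of $\tau_\pm$ satisfy
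\[
(W_x\psi_\pm)^{\ot m}~=~e^{\I m\,\tr{\tau_\pm H}}(W_0\psi_\pm)^{\ot m}+o(1).
\]
Write $\Xi_x=U_xW_x^{\ot m}$ with isometries $U_x$ defined on $\cE^{\ot m}$. It follows that
\[
\tr{\tau_\pm^{\ot m}\Xi_0^\dagger\Xi_x}~=~e^{\I m\,\tr{\tau_\pm H}}z+o(1),
\]
where $z$ is the expectation of $U_0^\dagger U_x$ in the environment state common to both signs. By \eqref{eq:hybrid} both left-hand sides tend to $1$, which is impossible. Thus $H=O(\delta^2)$, and \eqref{eq:ref} holds.

\subsection{A normal form}

Let $\psi_\tau\in\C^{a'}\ot\C^{a'}$ purify $\tau$, and let $\cH:=\C^{b'}\ot\C^{a'}$ comprise the output and the purifying system. Write the Schmidt decomposition
\[
\Psi_0:=W_0\psi_\rho=\sum_i\sqrt{\mu_i}\,\ket{i,i}\in\cH\ot\cE,\qquad\mu_1\geq\mu_2\geq\ldots
\]
For $\tau\sim\rho$, some unitary on $\cH$ takes $W_0\psi_\tau$ to $\Psi_0$. Let $\Psi_x=\Psi_x(\tau)$ be the image of $W_x\psi_\tau$ under this unitary, which we take to be $\1$ for $\tau=\rho$. All estimates below are uniform in $\tau$.

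We may assume that all ratios $\mu_i/\delta^2$ and $\mu_i/(\mu_j+\delta^2)$ converge in $[0,\infty]$. Call $i$ \emph{large} if $\mu_i/\delta^2\to\infty$, and \emph{small} otherwise. Write $j\prec i$ if $\mu_i/(\mu_j+\delta^2)\to\infty$. Let $\mu$ be the least $\mu_i$ with $i$ large, let $P$ project onto the large indices in $\cE$, and let $Q:=\1-P$. Put
\[
W_*:=PW_0/\|P\Psi_0\|,\qquad\Omega:=W_*\psi_\rho=\sum_{i\text{ large}}\sqrt{\lambda_i}\,\ket{i,i},
\]
where $\lambda_i=\mu_i(1+O(\delta^2))$. Since $\rho^{-1}=O(1)$, we have $QW_x=O(\delta)$. Hence
\begin{equation}\label{eq:star}
W_*^\dagger W_*=\1+O(\delta^2),\quad W_*^\dagger W_x=\1+O(\delta^2),\quad\ip{\Omega|\Psi_x}=1+O(\delta^2).
\end{equation}

\begin{lemma}[Rotating the environment]\label{lem:rot}
Let $g$ be anti-Hermitian on $\cE$, with $g=o(1)$, $g\Omega=O(\delta)$ and $W_0^\dagger gW_0=o(\delta)$. For each $x$ there is a unitary $u=\1+o(1)$ on $\cE$ with $D(uW_x,W_x)=O(\delta)$ and
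\[
u\Omega=\Omega+g\Omega+o(\delta),\quad u^\dagger\Omega=\Omega-g\Omega+o(\delta),\quad u\Psi_x=\Psi_x+g\Omega+o(\delta).
\]
\end{lemma}
\begin{proof}
We have $g\Psi_x=g\Omega+o(\delta)$, hence $gW_x=O(\delta)$ and $W_x^\dagger gW_x=o(\delta)$. By Lemma \ref{lem:pre} there is an anti-Hermitian $\tilde g=g+o(\delta)$ with $W_x^\dagger\tilde gW_x=0$. For $u:=e^{\tilde g}$, Taylor's formula gives $\|\1-W_x^\dagger uW_x\|\leq\|\tilde gW_x\|^2/2$ and the three expansions.
\end{proof}

For $g=0$ we take $u=\1$. We first use the lemma to remove the components $\ip{i,j|\Psi_x}$ with $j\prec i$, for all $\tau$ at once. In terms of the Kraus operators $A_{x,i}:=\bra{i}_{\cE}W_x$,
\[
\ip{i,j|\Psi_x}=\mu_i^{-1/2}\,\tr{\tau A_{0,i}^\dagger A_{x,j}},\qquad\|A_{x,j}\|=O(\sqrt{\mu_j}+\delta)=o(\sqrt{\mu_i}).
\]
Replacing $A_{0,i}$ by $A_{x,i}$ changes the product by $o(\delta\sqrt{\mu_i})$. The new product lies in $\cS(T'_x)$ and has norm $o(\sqrt{\mu_i})$. By Lemma \ref{lem:pre} and $W_x=W_0+O(\delta)$, it is within $o(\delta\sqrt{\mu_i})$ of $\cS(T'_0)$. So these components are independent of $\tau\sim\rho$ up to $o(\delta)$, and they are $O(\delta)$.

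Put $N:=\sum_{j\prec i}\lambda_i^{-1/2}\ip{i,j|\Psi_x(\rho)}\,\ket j\bra i$ on $\cE$. Then $N=O(\delta/\sqrt\mu)=o(1)$, and $N\Omega$ consists of the components to be removed. Moreover $N^\dagger\Omega=o(\delta)$ and $W_0^\dagger NW_0=o(\delta)$, because $\mu_j/\mu_i\to0$ for $j\prec i$. Apply Lemma \ref{lem:rot} to $g=N^\dagger-N$, and replace $W_x$ by $uW_x$. This preserves $W_0$, \eqref{eq:ref} and \eqref{eq:star}, and makes the components $o(\delta)$.

Call an operator $B$ on $\cH$ \emph{tame} if
\[
\ip{\Omega|B\Omega}=0,\qquad B\Omega=O(\delta),\qquad B^\dagger\Omega=O(\delta),\qquad B=O(\delta/\sqrt\mu).
\]
The remaining components of $\Psi_x-\ip{\Omega|\Psi_x}\Omega$ are of two kinds. Either $j$ is large and $\mu_i=O(\mu_j)$, in which case they arise from $\Omega$ by a multiple $O(\delta/\sqrt{\lambda_j})$ of $\ket i\bra j$ on $\cH$. Or both indices are small. This gives the normal form
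\begin{equation}\label{eq:normal}
\Psi_x~=~\ip{\Omega|\Psi_x}\Omega+B_x\Omega+\chi_x+o(\delta),
\end{equation}
where $B_x$ is tame and $\chi_x=O(\delta)$ has only small indices in both factors. Both may depend on $\tau$.

\subsection{Expansion of the tensor powers}

Now choose $n$ such that $s:=m\delta^2$ tends to $0$ so slowly that $m\mu\to\infty$ and $\sqrt\Delta=o(s)$. A diagonal argument permits this, since $m\mu\to\infty$ and $\Delta\to0$ whenever $s$ is bounded below. Write $\Xi_x=U_xW_x^{\ot m}$ as before, and put
\[
Y_{xy}:=U_x^\dagger U_y-\1,\qquad\Omega_m:=\Omega^{\ot m},\qquad\eta_x:=(U_x-U_0)\Omega_m .
\]
By \eqref{eq:hybrid} and \eqref{eq:star}, $\Xi_x-\Xi_y$ and $W_x^{\ot m}-W_*^{\ot m}$ are $O(\sqrt s)$, and $W_x^{\dagger\ot m}Y_{xy}W_y^{\ot m}=O(s)$. Since $Y_{xy}=U_x^\dagger(U_y-U_x)=Y_{yx}^\dagger$, we get
\begin{equation}\label{eq:Y}
(U_x-U_y)W_*^{\ot m}=O(\sqrt s),\qquad W_*^{\dagger\ot m}Y_{xy}W_*^{\ot m}=O(s).
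\end{equation}

Let $B^{(m)}$ be the sum of $B$ over the $m$ sites. For $v\perp\Omega$, let $v^{(m)}$ be the sum of the $m$ vectors obtained from $\Omega_m$ by replacing one factor by $v$. Thus $\|v^{(m)}\|=\sqrt m\|v\|$.

If $B$ is tame, terms in which some site occurs only once drop out of its fourth moment, so
\[
\|B^{(m)\dagger}B^{(m)}\Omega_m\|^2=O(m^2\delta^4+m\delta^4/\mu)=O(s^2).
\]
The operator $Z:=U_x-U_y$ acts on the environments, so it commutes with $B^{(m)}$. Consequently
\begin{equation}\label{eq:moment}
\|ZB^{(m)}\Omega_m\|^2=\ip{Z\Omega_m|ZB^{(m)\dagger}B^{(m)}\Omega_m}=O(s^{3/2})=o(s).
\end{equation}

By \eqref{eq:star} and \eqref{eq:normal}, $\Psi_x^{\ot m}=\Omega_m+B_x^{(m)}\Omega_m+\chi_x^{(m)}+o(\sqrt s)$. Insert this into $\ip{\Psi_x^{\ot m}|Y_{xy}\Psi_y^{\ot m}}$. The remainders contribute $o(s)$ by \eqref{eq:Y}. By \eqref{eq:moment}, so does every term that pairs a vector $B^{(m)}\Omega_m$ with anything other than $\Omega_m$. A factor $\chi$ paired with a factor $\Omega$ gives zero, because their supports in $\cH$ are orthogonal. What remains is
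\begin{equation}\label{eq:exp}
\begin{split}
\ip{\Psi_x^{\ot m}|Y_{xy}\Psi_y^{\ot m}}~=~&\ip{\Omega_m|Y_{xy}\Omega_m}+\ip{\Omega_m|Y_{xy}(B_x^\dagger+B_y)^{(m)}\Omega_m}\\
&+m\ip{\chi_x|\overline Y_{xy}\chi_y}+o(s).
\end{split}
\end{equation}
Here $\overline Y_{xy}$ is the operator on $\cE$ obtained by taking the expectation of $Y_{xy}$ in $\Omega$ on all sites but one, and averaging over that site.

We next show that the second term comes from rotations of a single environment. Define $w_x\perp\Omega$ by $m\ip{v|w_x}=\ip{U_0v^{(m)}|\eta_x}$ for all $v\perp\Omega$. Bessel's inequality gives the matrix inequality
\begin{equation}\label{eq:bessel}
m\big(\ip{w_x|w_y}\big)_{xy}~\leq~\big(\ip{\eta_x|\eta_y}\big)_{xy}~.
\end{equation}
In particular $w_x=O(\delta)$. Also, $w_x$ has only large indices in $\cH$, because $U_x$ does not act on $\cH^{\ot m}$. For tame $B$, expanding $U_x\Omega_m=U_0\Omega_m+\eta_x$ and using \eqref{eq:moment} gives
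\begin{equation}\label{eq:lin0}
\ip{\Omega_m|Y_{xy}B^{(m)}\Omega_m}=m\ip{w_x|B\Omega}+m\ip{B^\dagger\Omega|w_y}+o(s).
\end{equation}
The left-hand side vanishes for $x=y$. For large indices $i\leq j$, take $B=\delta\lambda_i^{-1/2}\ket i\bra j$ minus its mean. With $w_{ij}:=\ip{i,j|w_x}$ we find
\[
w_{ji}=-\sqrt{\lambda_j/\lambda_i}\;\overline{w_{ij}}+o(\delta).
\]
Define an anti-Hermitian operator $g_x=Pg_xP$ on $\cE$ by $\bra jg_x\ket i:=w_{ij}/\sqrt{\lambda_i}$ for $i<j$ and $\bra ig_x\ket i:=\I\,\mathrm{Im}\,w_{ii}/\sqrt{\lambda_i}$. Then $g_0=0$, $g_x=o(1)$, and $g_x\Omega=Pw_x+o(\delta)$. Equation \eqref{eq:lin0} becomes
\begin{equation}\label{eq:lin}
\ip{\Omega_m|Y_{xy}B^{(m)}\Omega_m}=m\ip{\Omega|B(g_y-g_x)\Omega}+o(s).
\end{equation}

To apply Lemma \ref{lem:rot} to $g_y$, we must check that $W_0^\dagger g_yW_0=o(\delta)$. Let $A$ be a fixed operator on the purifying system, and $B:=\delta(A-\ip{\Omega|A\Omega})$. The mean of $B$ in $\psi_\rho$ is $O(\delta^3)$ by \eqref{eq:star}, so $B^{(m)}\psi_\rho^{\ot m}=O(\sqrt s)$. As $B$ commutes with $W_*$, the left-hand side of \eqref{eq:lin} is $O(s^{3/2})$ by \eqref{eq:Y}. Setting $x=0$ and using $\ip{\Omega|g_y\Omega}=o(\delta)$, we get $\ip{\Omega|Ag_y\Omega}=o(\delta)$ for every $A$. Since $\rho^{-1}=O(1)$ and $g_y=Pg_yP$, this is the required estimate.

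\subsection{The single-copy dilations}

Let $u_x$ be the unitary that Lemma \ref{lem:rot} associates with $g_x$. The block matrix $(\1+\overline Y_{xy})$ is positive with identities on its diagonal, and hence so is $(\1+Q\overline Y_{xy}Q)$. Write the latter as $(v_x^\dagger v_y)$ with isometries $v_x$, and define
\[
V'_x:=v_xu_xW_x .
\]
These are dilations of the $T'_x$ that do not depend on $\tau$. They satisfy $\Gamma'_{xy}=O(\delta^2)$, because $D(u_xW_x,W_0)$ and $Qu_xW_x$ are $O(\delta)$.

The operator $z_{xy}:=u_x^\dagger u_y-\1=z_{yx}^\dagger$ is $o(1)$, and $z_{xy}\Omega=(g_y-g_x)\Omega+o(\delta)$. Also $Qu_x\Psi_x=\chi_x+o(\delta)$. With \eqref{eq:normal} this gives
\begin{equation*}
\begin{split}
\ip{v_xu_x\Psi_x|v_yu_y\Psi_y}-\ip{\Psi_x|\Psi_y}~=~&\ip{\Omega|z_{xy}\Omega}+\ip{\Omega|(B_x^\dagger+B_y)(g_y-g_x)\Omega}\\
&+\ip{\chi_x|\overline Y_{xy}\chi_y}+o(\delta^2).
\end{split}
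\end{equation*}
After multiplication by $m$, the terms that depend on $\tau$ are exactly those of \eqref{eq:exp} and \eqref{eq:lin}. Since $1-\ip{\Psi_x|\Psi_y}^m=m(1-\ip{\Psi_x|\Psi_y})+O(s^2)$, we conclude that
\begin{equation}\label{eq:tensor}
\tr{\tau^{\ot m}(\1-\Xi_x^\dagger\Xi_y)}~=~m\big(\tr{\tau\Gamma'_{xy}}+\varphi_{xy}\big)+o(s),
\end{equation}
where $\varphi_{xy}:=\ip{\Omega|z_{xy}\Omega}-\ip{\Omega_m|Y_{xy}\Omega_m}/m$.

The matrix $\varphi$ is Hermitian with zero diagonal, and it is $O(\delta^2)$ by \eqref{eq:tensor}. Furthermore,
\[
m\widehat\varphi_{xy}=\ip{\eta_x|\eta_y}-m\ip{Pw_x|Pw_y}+o(s),
\]
which is positive up to $o(s)$ by \eqref{eq:bessel}. So $\varphi$ is as in Lemma \ref{lem:pad}. Finally, by \eqref{eq:hybrid} the left-hand side of \eqref{eq:tensor} equals $n\,\tr{\omega\Gamma_{xy}}+o(s)$ for the state $\omega:=\Lambda^*(\tau^{\ot m})$. Dividing by $n$ gives \eqref{eq:single} and proves Proposition \ref{prop:single}.\qed

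\section{Closed criteria}\label{sec:closed}

\subsection{Unitary gates}

Let $f:U(d)\to U(d')$ be continuously differentiable, with $f(e^{\I\theta}U)$ proportional to $f(U)$. Let $K$ consist of the pairs of conjugations by $U$ and $f(U)$. For Hermitian $H$ define $f'_U(H)$ by $f(Ue^{\I tH})=f(U)\big(\1+\I tf'_U(H)+o(t)\big)$.

\begin{corollary}[Converting unknown gates]\label{cor:gates}
Let $c(U)$ be the infimum of all $c$ such that, for some real linear functional $\alpha$, the map $H\mapsto f'_U(H)+\alpha(H)\1$ is positive and sends $\1$ to $c\1$. Then $R(K)=1/\sup_Uc(U)$.
\end{corollary}
\begin{proof}
All states are equivalent here, and every dilation is the tensor product of the gate with a unit vector.

Let $r<1/\sup c$. With suitable phases, a cluster has the form $V_x=Ue^{\I H_x}\ot\xi_x$ with $H_x=O(\delta^2)$. Then $\Gamma_{xy}=\I(H_x-H_y)+\varphi_{xy}\1+o(\delta^2)$, where $\varphi_{xy}=1-\ip{\xi_x|\xi_y}$. Choose $\alpha$ such that $\Lambda:=rf'_U+\alpha(\cdot)\1$ is positive and unital, adding a multiple of the trace if necessary. Pad the dilations $f(Ue^{\I H_x})$ by $(\varphi_{xy}+\I\alpha(H_x-H_y))/r$. The Gram condition then holds with $\omega=\Lambda^*(\tau)$.

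Conversely, assume the Gram condition. Let $H_1,\ldots,H_l$ be a basis of the Hermitian matrices with $\|H_x\|\leq1/2$, let $H_0=0$, and take $V_x=Ue^{\I\delta^2H_x}\ot\xi$. Then $\Gamma'_{x0}=\delta^2(\I f'_U(H_x)+z_x\1)+o(\delta^2)$ with scalars $z_x$. The imaginary part of (ii) says that for each $\tau$ some $\omega$ satisfies
\[
\big|r\,\tr{\tau f'_U(H_x)}+r\,\mathrm{Im}\,z_x-\tr{\omega H_x}\big|\leq\epsilon+o(1).
\]
Let $\delta\to0$ and then $\epsilon\to0$, along subsequences, and define $\alpha(H_x):=\lim r\,\mathrm{Im}\,z_x$. The dual of $rf'_U+\alpha(\cdot)\1$ maps states to states. Hence $c(U)\leq1/r$.
\end{proof}

\begin{example}[Transposition and inversion]
Let $d\geq2$. For $f(U)=U^T$, the map $f'_U$ is a transposition up to unitary conjugation, so $c\leq1$. The eigenvalues of the image of a rank-one projection spread over an interval of length $1$, so $c\geq1$. For $f(U)=U^\dagger$ we have $f'_U(H)=-UHU^\dagger$. With $\alpha(H)=\tr{AH}$, positivity means $A\geq\1$, so $c=d-1$. The optimal rates are therefore $1$ and $1/(d-1)$. For the exact conversion into a single gate, the corresponding program with \emph{complete} positivity gives lower bounds of $d+1$ and $d^2-1$ calls \cite{OYM}.
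\end{example}

\subsection{Smooth families of noisy channels}

We identify $T$ with its Choi matrix $C\in\cM_b\ot\cM_a$, normalized by $\mathrm{tr}_1C=\1$. Let $\cX:=\{X:\mathrm{tr}_1X=0\}$. For $C>0$, a state $\omega$, $X\in\cX$ and $0<t<1$, define
\begin{align*}
G_{C,\omega}(X)&:=\tr{(\1\ot\omega^T)XC^{-1}X^\dagger},\\
I_{C,\omega,t}(X)&:=\min\Big\{\frac{G_{C,\omega}(X_1)}t+\frac{G_{C,\omega}(X_2^\dagger)}{1-t}~\Big|~X_1,X_2\in\cX,~X_1+X_2=X\Big\}.
\end{align*}
For a state with eigenvalues $\lambda_i$ this is $\sum_{ij}|X_{ij}|^2/((1-t)\lambda_i+t\lambda_j)$, the Fisher information of \cite{YT}.

Let $\mathcal N$ be an embedded $C^1$ manifold of channels with $C>0$, and let $f$ be a $C^1$ map from $\mathcal N$ to channels with invertible Choi matrices. Let $K$ be the graph of $f$ over a compact set $K_0\subseteq\mathcal N$ which is the closure of its interior in $\mathcal N$. We extend the derivative $f'_C$ to the complexified tangent space $\mathcal T_C\subseteq\cX$.

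\begin{corollary}[Fisher information criterion]\label{cor:fisher}
In this situation,
\[
R(K)~=~\inf_{C\in K_0}\;\inf_{\tau>0}\;\sup_{\omega>0}\;\inf_{0<t<1}\;\inf_{0\neq X\in\mathcal T_C}\;\frac{I_{C,\omega,t}(X)}{I_{f(C),\tau,t}(f'_CX)}~,
\]
where $\tau$ and $\omega$ range over states.
\end{corollary}
\begin{proof}
Let $\tau,\omega>0$. The two innermost infima are at least $r$ iff $f'_C$ has a Hermiticity-preserving linear extension $L:\cX\to\cX'$ with
\begin{equation}\label{eq:L}
r\,G_{f(C),\tau}(LX)\leq G_{C,\omega}(X)\qquad\text{for all }X\in\cX.
\end{equation}
Indeed, such an $L$ maps the decompositions of $X$ to decompositions of $f'_CX$. Conversely, Lemma \ref{lem:ext} in Appendix \ref{app:ext} gives an extension that satisfies \eqref{eq:L} for both forms $G(X)$ and $G(X^\dagger)$, and we average it with $X\mapsto L(X^\dagger)^\dagger$.

Regard a dilation $V$ as the square matrix of its vectorized Kraus operators, and define $W(X):=X(V^\dagger)^{-1}$ in this representation. As an operator on $\C^a$ it satisfies $V^\dagger W(X)=0$ and $\tr{\omega W(X)^\dagger W(X)}=G_{C,\omega}(X)$. Every $W$ with $V^\dagger W=0$ arises in this way from some $X\in\cX$.

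If $X=O(\delta)$, then a channel $\tilde C=C+X+X^\dagger+o(\delta)$ has a dilation
\begin{equation}\label{eq:lift}
\tilde V=V+W(X)+o(\delta)\qquad\text{with}\qquad D(\tilde V,V)=O(\delta).
\end{equation}
To see this, note that $V+W(X)$ has Choi matrix $\hat C=\tilde C+o(\delta)$, and multiply it by $\tilde C^{1/2}\hat C^{-1/2}=\1+o(\delta)$. The result satisfies $V^\dagger\tilde V=\1+\I H+O(\delta^2)$ with $H=o(\delta)$. As the operator system is all of $\cM_a$, a rotation of the environment by $o(\delta)$ removes $H$. The same applies to the outputs.

Let $r/(1-\gamma)$ be below the claimed value, where $0<\gamma<1$. Given a cluster and $\tau_0$, take $\omega$ and $L$ from \eqref{eq:L} for $C_0$, the rate $r/(1-\gamma)$, and the state $(1-\gamma)\tau_0+\gamma\1/a'$. Then $L$ is bounded uniformly, and \eqref{eq:L} holds for $r$ and $\tau_0$. Write $V_x=V_0+W(X_x)+O(\delta^2)$. We have
\[
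f(C_x)=f(C_0)+LX_x+(LX_x)^\dagger+o(\delta),
\]
so \eqref{eq:lift} provides dilations $V'_x$ along $LX_x$. By \eqref{eq:L}, the matrix $\tr{\omega\Gamma_{xy}}/r-\tr{\tau_0\Gamma'_{xy}}$ is as in Lemma \ref{lem:pad}. Padding by it verifies the Gram condition, since only $\tau_0$ is equivalent to $\tau_0$.

Conversely, assume the Gram condition. Let $C$ be an interior point of $K_0$, and $\tau>0$. Take a real basis $X_1,\ldots,X_l$ of $\{X\in\cX:X+X^\dagger\in\mathcal T_C\}$. By \eqref{eq:lift} there are $O(\delta)$-clusters with $V_x=V_0+\delta W(X_x)+o(\delta)$. Project the resulting $(V'_x-V'_0)/\delta$ onto the minimal environment of $V'_0$, which can only decrease their Gram matrix. Letting $\delta\to0$ and then $\epsilon\to0$, we obtain a state $\omega$ and $X'_x\in\cX'$ with $X'_x+X_x'^\dagger=f'_C(X_x+X_x^\dagger)$ and
\[
r\,G_{f(C),\tau}\Big(\sum_xc_xX'_x\Big)\leq G_{C,\omega}\Big(\sum_xc_xX_x\Big)\qquad\text{for all }c\in\C^l.
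\]
So $X_x\mapsto X'_x$ defines a complex linear map $L$ obeying \eqref{eq:L}. The real span of the $X_x$ contains all anti-Hermitian elements of $\cX$, and $L$ keeps them anti-Hermitian. Hence $L$ is defined on $\cX$, preserves Hermiticity, and extends $f'_C$. By compactness, such $L$ and $\omega$ exist at every $C\in K_0$. Mixing $\omega$ with $\1/a$ makes it invertible at an arbitrarily small loss in $r$.
\end{proof}

\subsection{States of varying rank}

Finally, the extension problem of \cite{HJRW} is itself a special case of Theorem \ref{th:main}.

\begin{corollary}[Change of rank]\label{cor:rank}
Let $\rho_i\in\cM_d$ and $\rho'_i\in\cM_{d'}$ be finitely many states. Let $K$ consist of the pairs $\big((1-p)\oplus p\rho_i,\,(1-p)\oplus p\rho'_i\big)$ with $p\in[0,1]$. Then $R(K)$ is the largest $q$ for which a completely positive trace-non-increasing map $\Lambda$ satisfies $\Lambda(\rho_i)=q\rho'_i$ for all $i$. In particular, $R(K)>0$ iff $\rho_i\mapsto\rho'_i$ has a completely positive extension.
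\end{corollary}
\begin{proof}
The operation $q\,\mathrm{id}\oplus\Lambda$ succeeds on each copy with probability $q$, and then produces the exact output. By the law of large numbers, $R(K)\geq q$.

Conversely, assume the Gram condition at rate $r$. Let $\psi_x$, $x=(i,u)$, be the images of a purification of $\rho_i$ under the $d^2$ Weyl unitaries $u$ on the purifying system. Let $V_0$ purify $1\oplus0$, and put $V_x:=\sqrt{1-p}\,V_0\oplus\sqrt p\,\psi_x$ with $p=\delta^2/2$. Projecting the output of $V'_x-V'_0$ onto the second summand gives $\sqrt p\,\psi'_x$, where $\psi'_x$ purifies $\rho'_i$. Comparing $\widehat\Gamma$ with $\widehat\Gamma'$ and passing to the limit, we find purifications with $r(\ip{\psi'_x|\psi'_y})\leq(\ip{\psi_x|\psi_y})$ as matrices. So there is a contraction $Z$ with $Z\psi_x=\sqrt r\,\psi'_x$. The average of $\ket{\psi_x}\bra{\psi_x}$ over $u$ is $\rho_i\ot\1/d$. Hence $\Lambda(X):=\mathrm{tr}_{\cE}[Z(X\ot\1/d)Z^\dagger]$ sends $\rho_i$ to $r\rho'_i$.
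\end{proof}

\begin{example}[Fisher information does not suffice]
The map $S(X):=X^T/2+\tr X\,\1/4$ on $\cM_2$ is self-dual and satisfies the Schwarz inequality, but it is not completely positive \cite{Choi}. Let $f$ on $\cM_3$ be the pinching onto $\C\oplus\cM_2$ followed by $\mathrm{id}\oplus S$. Then
\[
\tr{\rho f^*(Y)^\dagger f^*(Y)}\leq\tr{f(\rho)Y^\dagger Y},
\]
which by duality gives \eqref{eq:L} with $r=1$ and $L=f$. By Corollary \ref{cor:fisher}, the rate of $\rho\mapsto f(\rho)$ on the states $\rho\geq\gamma\1$ is at least $1$, however small $\gamma>0$ is. On the set of all states, however, the rate is $0$, by Corollary \ref{cor:rank} applied to four linearly independent qubit states.
\end{example}

\appendix

\section{Proof of Lemma \ref{lem:est}}\label{app:est}

Fix unit vectors $\phi_1,\ldots,\phi_L$ whose projections span $\cM_a$. Spend half of the calls on maximally entangled inputs. An informationally complete measurement and Chebyshev's inequality give an isometry $V_1$ with $\min_\theta\|e^{\I\theta}V-V_1\|\leq c/\sqrt n$, except with probability $\eta/3$. The numbers $z_i:=\ip{V_1\phi_i|V\phi_i}$ then satisfy $1\geq|z_i|\geq1-c^2/(2n)$. Let $\theta_i:=\arg(z_i/z_1)$.

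For each $i\geq2$, spend $k=\lfloor c'n\rfloor$ calls on $k^{-1/2}\sum_{j<k}\ket j\ot\phi_1^{\ot(k-j)}\ot\phi_i^{\ot j}$. These inputs do not depend on $V_1$, so all calls are parallel. Up to a phase and an error $c\sqrt{c'}$ in norm, the result is
\[
k^{-1/2}\sum_{j<k}e^{\I j\theta_i}\ket j\ot(V_1\phi_1)^{\ot(k-j)}\ot(V_1\phi_i)^{\ot j}.
\]
Apart from the phases, the summands are known orthonormal vectors. A measurement in their Fourier basis returns $\theta_i$ modulo $2\pi$ within $t/k$, except with probability $O(1/t)$. With $c'$ small and $t$ large, at most $\eta n$ calls are made, and all bounds hold together with probability at least $1-\eta$.

Let $\widehat V$ be any isometry that satisfies the same bounds for the observed data. Choose the phases of $V$ and $\widehat V$ such that $z_1>0$ for both. Then both are $V_1+O(n^{-1/2})$, and their numbers $z_i$ agree up to $O(1/n)$. Thus $V_1^\dagger(\widehat V-V)=O(1/n)$, and \eqref{eq:id2} gives $\1-\widehat V^\dagger V=O(1/n)$.\qed

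\section{Extensions that contract two norms}\label{app:ext}

For a one-dimensional subspace, the following is the Calder\'on property of Hilbert couples \cite{Ameur}. The comparison of Gaussian shift models in \cite{YT} is closely related to the general case.

\begin{lemma}\label{lem:ext}
Let $A,B>0$ on $\cX$ and $A',B'>0$ on $\cX'$. Put $A_t:=tA+(1-t)B$, and define $A'_t$ likewise. Let $f$ map a subspace of $\cX$ linearly into $\cX'$, with $\ip{fX|A_t'^{-1}fX}\leq\ip{X|A_t^{-1}X}$ for all $X$ in the subspace and all $0<t<1$. Then $f$ has a linear extension $L$ with $LAL^\dagger\leq A'$ and $LBL^\dagger\leq B'$.
\end{lemma}
\begin{proof}
The pairs of operators that dominate $(LAL^\dagger,LBL^\dagger)$ for some extension $L$ form a closed convex set. If it misses $(A',B')$, then there are $P_1,P_2\geq0$ with
\[
\inf_L\big(\tr{P_1LAL^\dagger}+\tr{P_2LBL^\dagger}\big)>\tr{P_1A'}+\tr{P_2B'}.
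\]
A small perturbation makes $P_1,P_2>0$. Diagonalizing both by a congruence, we find a basis $y_k$ and numbers $t_k\in(0,1)$ with $P_1=\sum_kt_k\ket{y_k}\bra{y_k}$ and $P_2=\sum_k(1-t_k)\ket{y_k}\bra{y_k}$. By assumption,
\[
|\ip{y_k|fX}|^2\leq\ip{y_k|A'_{t_k}y_k}\,\ip{X|A_{t_k}^{-1}X}.
\]
The Hahn-Banach theorem extends $X\mapsto\ip{y_k|fX}$ to a functional $\bra{x_k}$ with $\ip{x_k|A_{t_k}x_k}\leq\ip{y_k|A'_{t_k}y_k}$. Then $L^\dagger y_k:=x_k$ defines an extension, and summing over $k$ contradicts the strict inequality.
\end{proof}

In Corollary \ref{cor:fisher}, $A^{-1}$ and $B^{-1}$ represent the forms $G(X)$ and $G(X^\dagger)$, with an additional factor $r$ on the output side. Then $A_t^{-1}$ represents the Fisher information with parameter $t$, and $LAL^\dagger\leq A'$ is equivalent to $L^\dagger A'^{-1}L\leq A^{-1}$.

\end{document}
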